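\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\CC}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\Norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\title{Polynomial Copy Complexity of Quantum Protocols\\ with Noisy Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider two-party quantum protocols that may consume arbitrarily many copies of a fixed noisy entangled state. Here noisy means that the maximal correlation is below one, as it is for every state of full rank. We prove a Newman theorem for this resource: a protocol whose messages and outputs occupy $r$ qubits can be reproduced to error $\varepsilon$, with the same pattern of messages, from $\operatorname{poly}(r/\varepsilon)$ copies and shared randomness. The bound does not depend on the input length and allows any number of rounds. Hence unlimited noisy entanglement reduces the quantum communication complexity of a Boolean function at most polynomially, up to an additive logarithm of the input length. For nonlocal games, the number of copies needed is polylogarithmic in the number of answers and independent of the number of questions. The proof approximates the local isometries by low-degree polynomials and compresses all of them with one random projection. For depolarized EPR pairs the bound is also polynomial in the inverse noise rate.
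\end{abstract}

\section{Introduction}
Newman's theorem says that $O(\log \ell)$ shared random bits suffice for any bounded-error communication protocol on $\ell$-bit inputs \cite{New91}. Whether shared entanglement can be economized in a similar way is a long-standing question. If Alice and Bob exchange $r$ qubits, how many copies of an entangled state can they usefully consume, and can these copies save more than a polynomial amount of communication? This paper answers both questions when the state is noisy.

For perfect entanglement the evidence is largely negative. Jain, Radhakrishnan, and Sen ruled out reductions that alter only the shared state \cite{JRS05}. The theorem $\mathrm{MIP}^*=\mathrm{RE}$ excludes every computable bound for nonlocal games \cite{JNV20}, even with answers of constant length \cite{DFN24}. Entanglement can be removed at an exponential cost in communication \cite{SZ08}. For noisy maximally entangled states, Yao \cite{Yao19} and Qin and Yao \cite{QY21} obtained computable bounds for one-round games by adapting the theory of noninteractive simulation. Qin and Yao later allowed quantum messages, with a bound exponential in the dimensions of the message spaces \cite{QY23}. Dong, Fu, Natarajan, Qin, Xu, and Yao improved the dependence on the questions and showed that the resulting proof systems with constant-length answers recognize exactly $\mathrm{NEXP}$ \cite{DFN24}. Dong, Jiang, Qin, Yao, and Zhou extended that characterization to polynomial-length answers for unital noise \cite{DJQ26}. Kundu and Lalonde studied communication complexity with noisy entanglement, including the amounts of noisy randomness and entanglement that protocols need \cite{KL26}. To our knowledge, no earlier bound on the number of copies is polynomial in the length of the messages, even for one round.

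We prove such a bound for every finite-dimensional state of maximal correlation below one. The marginals are arbitrary, and the interaction may have any number of rounds. The starting point is Wang's polynomial bound for classical noninteractive simulation \cite{Wan26}. Refining the random projection of Ghazi, Kamath, and Raghavendra \cite{GKR18}, Wang compresses all response functions with one common projection. The analysis of that step uses only the boundedness of the responses, so it loses no factor exponential in a degree. We follow this plan, and we also use the observation, exploited in \cite{Wan26}, that the source correlates only degrees logarithmic in the number of outputs. The classical projection is a substitution of variables, and it therefore maps strategies to strategies. A quantum substitution would have to clone the shared systems. Most of our work goes into replacing it.

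The argument has three steps. An entropy estimate first shows that, after a little extra noise, each party has an implementation whose isometries are close to polynomials of degree $\operatorname{poly}(r/\varepsilon)$ along every run. A centered hashing map then sends these polynomials to $N$ copies. It changes any uniformly bounded multilinear expression in degree-$D$ polynomials by $O(D^4/N)$. Last, polar decomposition turns the projected polynomials back into isometries.

Several ingredients come from elsewhere. Interactive strategies are described as in \cite{GW07,CDP09}. The entropy estimate is an operator form of Bakry--\'Emery interpolation \cite{BE85}, and entropy was used to produce low-degree squares in \cite{LRS15}. The hashing map is a relative of CountSketch \cite{CCF02} and of Zhandry's small-range distributions \cite{Zha12}. Polynomial inequalities were used to control expansions in $1/N$ in \cite{Zha12,CGTV24}.

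\section{Main results and notation}
Let $\psi$ be a state on a finite-dimensional space $A\otimes B$. After restricting to supports, both marginals are invertible. Write $\cM_A,\cM_B$ for the two matrix algebras, $\ket\psi$ for a purification, and $\psi(X)$ for the expectation of $X$ in $\psi$ or in a tensor power of $\psi$. An element $x$ is \emph{centered} if $\psi(x)=0$, and $\Norm x_2^2=\psi(x^*x)$. The maximal correlation \cite{Bei13} is
\[
\rho=\max\bigl\{|\psi(x^*\otimes y)|:\ x\in\cM_A,\ y\in\cM_B\text{ centered},\ \Norm x_2,\Norm y_2\le1\bigr\}.
\]
It vanishes exactly for product states, which we exclude. If $\rho=1$, then $(x\otimes1-1\otimes y)\psi^{1/2}=0$ for some nonzero centered $x,y$. Thus $\rho<1$ whenever $\psi$ has full rank. Constants $C_\psi$ depend only on $\psi$, and constants in $O(\cdot)$ are absolute.

For $z\in\CC$ put $T_zx=zx+(1-z)\psi(x)1$ on either algebra. The same symbol denotes the $n$-fold tensor power. All maps are applied entrywise to rectangular matrices over $\cM_A^{\otimes n}$ or $\cM_B^{\otimes n}$. The expansion $T_zX=\sum_dz^dX^{=d}$ defines the homogeneous parts of $X$, its degree, and its truncations $X^{\le d}$. Checking on one copy gives
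\begin{equation}\label{eq:move}
\psi(T_zX\otimes Y)=\psi(X\otimes T_zY).
\end{equation}
A map on $\cM_A^{\otimes n}$ or $\cM_B^{\otimes n}$ is \emph{admissible} if it is a tensor product of $n$ unital completely positive maps, possibly different, each preserving the marginal of $\psi$. Admissible maps commute with every $T_z$ and with truncation. The map $T_z$ is admissible for $0\le z\le1$.

We use two classical inequalities. The Kadison--Schwarz inequality says that $\Phi(X)^*\Phi(X)\le\Phi(X^*X)$ for unital completely positive $\Phi$. Markov's inequality says that a polynomial $p$ of degree at most $d$ satisfies $\sup|p'|\le(2d^2/a)\sup|p|$ on an interval of length $a$.

\subsection*{Simulation of interactive devices}
An \emph{$r$-call device} for Alice on $n$ copies is a sequence of isometries
\[
U_t:\CC^2\otimes H_{t-1}\to\CC^2\otimes H_t\qquad(1\le t\le r),\qquad H_0=A^{\otimes n},
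\]
with finite-dimensional memories $H_t$. In each call the device receives one qubit and returns one qubit. Bob's devices are defined in the same way, and the two initial memories hold $\psi^{\otimes n}$.

A \emph{referee} has a finite-dimensional private register in a fixed pure state, with one distinguished qubit. It follows a fixed schedule of $m\le2r$ steps and calls each device at most $r$ times. In step $j$ it applies a unitary $R_j$ to its register and passes the distinguished qubit through the scheduled device. At the end it measures a projection $\Pi$ on its register. We write $\acc(\mathsf A,\mathsf B)$ for its acceptance probability with devices $\mathsf A,\mathsf B$. A classical input given to a party at the start merely selects a device, so it does not count toward $r$.

\begin{theorem}\label{thm:main}
Suppose $0<\rho<1$. Let $n,r\ge1$, $0<\varepsilon<1/2$, and
\begin{equation}\label{eq:N}
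N\ge C_\psi\left(\frac{r}{\varepsilon(1-\rho)}\right)^{98}.
\end{equation}
There are a finitely supported random seed $\omega$ and maps $\mathsf A\mapsto\mathsf A_\omega$, $\mathsf B\mapsto\mathsf B_\omega$, from $r$-call devices on $n$ copies of $\psi$ to $r$-call devices on $N$ copies of $\psi$, such that
\[
\bigl|\E_\omega\acc(\mathsf A_\omega,\mathsf B_\omega)-\acc(\mathsf A,\mathsf B)\bigr|\le\varepsilon
\]
for all $\mathsf A,\mathsf B$ and every referee. Each new device uses $2r$ qubits of memory besides its share of the copies. For the depolarized EPR pairs
\[
\psi_\eta=(1-\eta)\ket{\mathrm{EPR}}\bra{\mathrm{EPR}}+\eta\,1/4,\qquad0<\eta\le1/2,
\]
we have $1-\rho=\eta$, and $C_\psi$ can be taken to be an absolute constant.
\end{theorem}

We have not tried to optimize the exponent. Section~\ref{sec:example} shows that $N$ must in general grow at least linearly in $r$, and that the theorem is false at $\eta=0$.

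\subsection*{Communication, games, and proof systems}
The first consequence is the analogue of Newman's theorem. Protocols have a fixed schedule of classical or quantum messages. Let $Q(f)$ be the bounded-error quantum communication complexity of $f$ with no shared resource, and let $Q^\psi(f)$ be the same quantity with unlimited copies of $\psi$.

\begin{corollary}\label{cor:newman}
Suppose $0<\rho<1$, and let $f$ be a partial Boolean function of two $\ell$-bit inputs, $\ell\ge2$. If a protocol with $c\ge1$ bits or qubits of communication computes $f$ with error $\delta$ using any number of copies of $\psi$, then a protocol with the same schedule computes $f$ with error $\delta+\varepsilon$ using $C_\psi(c/\varepsilon)^{98}$ copies and $O(\log(\ell/\varepsilon))$ shared random bits. In particular,
\[
Q(f)\le C_\psi\bigl(Q^\psi(f)+1\bigr)^{98}+O(\log\ell).
\]
\end{corollary}

In games and proof systems the best seed can be fixed, so no shared randomness is needed.

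\begin{corollary}\label{cor:games}
Suppose $0<\rho<1$. In a two-player nonlocal game with at most $S\ge2$ answers per player and any number of questions, $C_\psi(\varepsilon^{-1}\log S)^{98}$ copies of $\psi$ suffice to come within $\varepsilon$ of the value with unlimited copies.
\end{corollary}

\begin{corollary}\label{cor:nexp}
Consider a two-prover proof system with a polynomial-time quantum verifier, polynomially many rounds of quantum messages, and an inverse-polynomial gap. Suppose the provers share unlimited copies of $\psi_\eta$, where $\eta\le1/2$ is a polynomial-time computable rational number that is at least inverse polynomial in the input length. Then the language recognized is in $\mathrm{NEXP}$.
\end{corollary}

\noindent Sections~\ref{sec:smooth} and~\ref{sec:trunc} produce the polynomial approximations. Section~\ref{sec:proj} analyzes the projection, and Section~\ref{sec:proof} completes the proofs. Throughout, $K$ is a sufficiently large absolute constant and
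\begin{equation}\label{eq:param}
M=\left\lceil\frac{Kr}{\varepsilon(1-\rho)}\right\rceil,\qquad L=M^4,\qquad s=M^{-7},\qquad T=T_{1-s}.
\end{equation}

\section{Smooth amplitudes via entropy dissipation}\label{sec:smooth}
A device may scramble its memory in an arbitrary way, so its isometries need not be smooth. We first pass to a description that ignores such scrambling. We then add noise and choose a particular implementation.

\subsection{Gram operators and extra noise}
For bits $a,b$ put $U_t[ba]=\bra bU_t\ket a$. For a word $w=(b_1a_1,\dots,b_ta_t)$, define the \emph{amplitude} $V_t:\CC^{4^t}\otimes A^{\otimes n}\to H_t$ by
\[
V_t(\ket w\otimes v)=U_t[b_ta_t]\cdots U_1[b_1a_1]v.
\]
Bob's amplitudes are denoted by $W_t$. Suppose the first $j$ steps contain $t$ calls to Alice and $t'$ calls to Bob. Expanding each call as $\sum_{a,b}\ket b\bra a\otimes U_t[ba]$ shows that the global state is then
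\begin{equation}\label{eq:state}
(V_t\otimes W_{t'})\Omega_j,\qquad\Omega_j=\ket\psi^{\otimes n}\otimes\sum_{w,w'}\ket w\ket{w'}\otimes\chi_{w,w'}.
\end{equation}
The vectors $\chi_{w,w'}$ lie in the referee's register, depend only on the referee, and have norm at most one. Thus $\Norm{\Omega_j}\le4^r$. The indices $t,t'$ are always tied to $j$ in this way.

Let $J_{ba}$ be the isometry that appends the letter $ba$ to a word. Because each $U_t$ is an isometry, the Gram operators $P_t=V_t^*V_t$ satisfy
\begin{equation}\label{eq:strategy}
P_0=1,\qquad P_t\ge0,\qquad\sum_bJ_{ba}^*P_tJ_{ba'}=\delta_{aa'}P_{t-1}.
\end{equation}
Call any family $P=(P_t)_{t\le r}$ satisfying \eqref{eq:strategy} a \emph{strategy}. Strategies are preserved by convex combinations and by admissible maps, and $P_t=2^{-t}1$ is a strategy. If every $P_t$ is invertible, then
\begin{equation}\label{eq:canonical}
U_t[ba]=P_t^{1/2}J_{ba}P_{t-1}^{-1/2}
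\end{equation}
defines a device with memories $\CC^{4^t}\otimes A^{\otimes n}$ and amplitudes $V_t=P_t^{1/2}$. We call it the \emph{canonical device} of $P$.

Every strategy is a limit of invertible ones. Hence the following properties of devices hold for all strategies $P,Q$. The entries of $P_t$ have norm at most one, $\Norm{P_t}\le4^r$, and
\begin{equation}\label{eq:normal}
\langle\Omega_j,(P_t\otimes Q_{t'})\Omega_j\rangle=1,\qquad\acc(P,Q):=\langle\Omega_m,(P_t\otimes Q_{t'}\otimes\Pi)\Omega_m\rangle\in[0,1].
\end{equation}

The next lemma is the only place where $\rho<1$ is used.

\begin{lemma}\label{lem:noise}
Let $d\ge1$ be an integer with $2^{8r}\rho^d\le1$. For all strategies $P,Q$ and all $z,z'\in[0,1]$,
\[
|\acc(T_zP,T_{z'}Q)-\acc(P,Q)|\le4d^2(1-zz')+2^{8r+1}\rho^d.
\]
\end{lemma}
\begin{proof}
Put $p(z)=\acc(T_zP,Q)$. By \eqref{eq:move}, we must compare $p(zz')$ with $p(1)$. The polynomial $p$ is a combination, with coefficients of modulus at most one, of at most $2^{8r}$ terms $\psi(T_zx\otimes y)$ with $\Norm x,\Norm y\le1$. On one copy, the form $\psi(x^*\otimes y)$ is the direct sum of the scalar $1$ and a form of norm $\rho$ on the centered subspaces. The coefficient of $z^i$ in $\psi(T_zx\otimes y)$ therefore has modulus at most $\rho^i\Norm{(x^*)^{=i}}_2\Norm{y^{=i}}_2$. By Cauchy--Schwarz, deleting the powers above $d$ changes $p$ by at most $2^{8r}\rho^d$ on $[0,1]$. Since $0\le p\le1$ there, the truncated polynomial is bounded by $2$. Markov's inequality bounds its derivative by $4d^2$.
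\end{proof}

\subsection{Square roots and the entropy potential}
Put $g(x)=x\log x$. The following estimate holds for each vector separately. This matters because Bob may steer Alice's system into a very unlikely subspace.

\begin{lemma}\label{lem:sqrt}
Let $Y$ be an operator on $H\otimes F$ with $0<\alpha\le Y\le\beta$. Let $e\in F$ be a unit vector, and put $Z=\bra eY\ket e$. For all $v\in H$ and $u_0>0$,
\[
\Norm{(Y^{1/2}-Z^{1/2}\otimes1)(v\otimes e)}\le\Bigl(\log\bigl(1+\tfrac{u_0}\alpha\bigr)\,\bigl\langle v,\bigl(\bra eg(Y)\ket e-g(Z)\bigr)v\bigr\rangle\Bigr)^{1/2}+\frac{\beta\Norm v}{\sqrt{u_0}}.
\]
\end{lemma}
\begin{proof}
Identify $Z$ with $Z\otimes1$, and put $S_u=\sqrt u\,(Y+u)^{-1/2}(Y-Z)(Z+u)^{-1}$. The resolvent identity, used twice, gives
\[
(Y+u)^{-1}-(Z+u)^{-1}=-(Z+u)^{-1}(Y-Z)(Z+u)^{-1}+u^{-1}S_u^*S_u.
\]
The first term on the right vanishes after compression by $e$. Since $g(x)=\int_0^\infty\bigl(\frac x{1+u}-1+\frac u{x+u}\bigr)du$, it follows that
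\[
\bigl\langle v,\bigl(\bra eg(Y)\ket e-g(Z)\bigr)v\bigr\rangle=\int_0^\infty\Norm{S_u(v\otimes e)}^2du.
\]
Similarly, $\sqrt x=\frac1\pi\int_0^\infty\bigl(\frac1{\sqrt u}-\frac{\sqrt u}{x+u}\bigr)du$ gives
\[
Y^{1/2}-Z^{1/2}=\frac1\pi\int_0^\infty(Y+u)^{-1/2}S_u\,du.
\]
Apply this operator to $v\otimes e$. On $[0,u_0]$, use $\Norm{(Y+u)^{-1/2}}\le(\alpha+u)^{-1/2}$ and Cauchy--Schwarz. For $u>u_0$, the integrand has norm at most $\beta u^{-3/2}$.
\end{proof}

Fix strategies with $P_t,Q_t\ge2^{-r}/M$ for all $t$. Choose $\mu,\nu$ independently and uniformly from $\{0,\dots,L-1\}$. From now on, $V_t$ and $W_t$ are the amplitudes of the canonical devices of $T^\mu P$ and $T^\nu Q$, and $X_j$ is the canonical isometry called in step $j$. Define
\[
\xi_j=(TV_t\otimes TW_{t'})\Omega_j.
\]

\begin{lemma}\label{lem:smooth}
There are random variables $\delta_j\ge0$ with $\E_{\mu,\nu}\delta_j^2=O(M^{-2})$ such that
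\begin{equation}\label{eq:defects}
\Norm{(TX_j)R_j\xi_{j-1}-\xi_j}\le\delta_{j-1}+\delta_j,\qquad\Norm{(TX_j)^*\xi_j-R_j\xi_{j-1}}\le\delta_{j-1}+\delta_j,
\end{equation}
and $\bigl|\Norm{\Pi\xi_m}^2-\acc(T^{\mu+1}P,T^{\nu+1}Q)\bigr|\le\delta_m^2$.
\end{lemma}
\begin{proof}
By Stinespring's theorem, Alice's map $T$ has the form $TX=\bra e\pi(X)\ket e$, where $\pi(X)=G^*(X\otimes1)G$ for a unitary $G$ and an ancilla in state $e$. Choose $\pi',e'$ likewise for Bob. Applying these homomorphisms to the canonical isometries gives two devices with Gram operators $T^{\mu+1}P$ and $T^{\nu+1}Q$. Their run consists of the unit vectors
\[
\zeta_j=\bigl(\pi(V_t)\otimes\pi'(W_{t'})\bigr)(\Omega_j\otimes e\otimes e').
\]
Projecting the ancillas onto $e\otimes e'$ sends $\zeta_j$ to $\xi_j\otimes e\otimes e'$. Let $\delta_j$ be the distance between these two vectors. If step $j$ calls Alice, then $\pi(X_j)R_j\zeta_{j-1}=\zeta_j$ and $\pi(X_j)^*\zeta_j=R_j\zeta_{j-1}$. Replacing each $\zeta$ by its projection and then projecting the ancillas proves \eqref{eq:defects}. A call to Bob is treated identically. The last assertion holds because $\Pi$ commutes with the projection.

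We now bound $\delta_j$. Abbreviate $P^\mu=T^\mu P_t$ and $Q^\nu=T^\nu Q_{t'}$. The vector $(\sqrt{P^{\mu+1}}\otimes\sqrt{Q^{\nu+1}})\Omega_j\otimes e\otimes e'$ lies in the range of the projection, so $\delta_j$ is at most its distance from $\zeta_j$. Change the two tensor factors one at a time and use $\bra{e'}\pi'(Q^\nu)\ket{e'}=Q^{\nu+1}$. This gives $\delta_j\le\delta_A+\delta_B$, where
\[
\delta_A=\Norm{\bigl(\pi(P^\mu)^{1/2}-(P^{\mu+1})^{1/2}\bigr)(v\otimes e)},\qquad v=(Q^{\nu+1})^{1/2}\Omega_j,
\]
and $\delta_B$ is the symmetric quantity. Introduce the potential
\[
h(\mu,\nu)=\langle\Omega_j,(g(P^\mu)\otimes Q^\nu)\Omega_j\rangle.
\]
The spectrum of $P^\mu$ lies in $[2^{-r}/M,4^r]$, so $\pm g(P^\mu)\le\log(4^rM)P^\mu$. Thus \eqref{eq:normal} gives $|h|\le\log(4^rM)=O(M)$. By \eqref{eq:move},
\[
\bigl\langle v,\bigl(Tg(P^\mu)-g(P^{\mu+1})\bigr)v\bigr\rangle=h(\mu,\nu+2)-h(\mu+1,\nu+1).
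\]
The right side telescopes along each of the $2L-1$ lines on which $\mu+\nu$ is constant. Its mean is therefore $O(M/L)$. Apply Lemma~\ref{lem:sqrt} with $Y=\pi(P^\mu)$ and $u_0=2^{10r}L$. The logarithm there is $O(M)$, and $\beta\Norm v\le4^r8^r$. Hence $\E\delta_A^2=O(M^2/L)=O(M^{-2})$. The same bound holds for $\delta_B$.
\end{proof}

\section{Polynomial approximation of the smoothed devices}\label{sec:trunc}
Truncation does not preserve operator norms, so products of truncated operators need care. We use three widely separated degrees. Put $\Delta_z=\ket\psi\bra\psi+z(1-\ket\psi\bra\psi)$ on one purified copy. A vector $v$, possibly with auxiliary registers, has \emph{degree at most $d$} if $\Delta_z^{\otimes n}v$ has degree at most $d$ in $z$. An operator of degree $d'$ raises the degree of a vector by at most $d'$.

\begin{lemma}\label{lem:tail}
If $X$ is a matrix over $\cM_A^{\otimes n}$ or $\cM_B^{\otimes n}$ and $v$ has degree at most $d$, then
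\[
\Norm{\bigl(TX-(TX)^{\le D}\bigr)v}\le(8/s)^{d+1}e^{-sD/2}\Norm X\Norm v.
\]
\end{lemma}
\begin{proof}
Let $p=s/8$ and $|z|\le1-4p$. Then $z'=(z-p)/(1-3p)$ has modulus at most one. On one copy,
\[
T_z(x)\Delta_p=p\,x\Delta_z+2p\,\psi(x)\Delta_{(1-z)/2}+(1-3p)\,\Delta_{z'}x\Delta_0.
\]
To verify this, consider $x=1$ and centered $x$ separately, and note that $x\ket\psi\perp\ket\psi$ in the second case. The right side is a convex combination of completely contractive maps of $x$. Taking tensor powers gives $\Norm{T_z(X)\Delta_p^{\otimes n}}\le\Norm X$. Hence $\Norm{T_z(X)v}\le p^{-d}\Norm X\Norm v$ for $|z|\le1-s/2$. Cauchy's estimate yields
\[
\Norm{X^{=i}v}\le(8/s)^d(1-s/2)^{-i}\Norm X\Norm v.
\]
Multiply by $(1-s)^i\le(1-s/2)^{2i}$ and sum over $i>D$.
\end{proof}

A \emph{test vector} is an expression
\[
\mathsf v(X,V,W)=X\,O\,(V\otimes W)\Omega_j,
\]
where $V=V_t$, $W=W_{t'}$, $O\in\{1,R_{j+1},\Pi\}$, and $X\in\{1,X_{j+1},X_j^*\}$. We will substitute other matrices of the same shapes for its three arguments. Define
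\[
\widetilde W=(TW)^{\le M^8},\qquad\widetilde V=(TV)^{\le M^{16}},\qquad\widetilde X=(TX)^{\le M^{24}}.
\]

\begin{lemma}\label{lem:test}
For every test vector and all admissible maps $\Phi_1,\Phi_2,\Phi_3$, the vector $\mathsf v(\Phi_1TX,\Phi_2TV,\Phi_3TW)$ has norm at most one and lies within $1/M$ of $\mathsf v(\Phi_1\widetilde X,\Phi_2\widetilde V,\Phi_3\widetilde W)$.
\end{lemma}
\begin{proof}
The operators $\Phi_1TX$ and $O$ are contractions. By Kadison--Schwarz, $(\Phi_2TV)^*(\Phi_2TV)\le\Phi_2T^{\mu+1}P_t$, and likewise for Bob. The families $\Phi_2T^{\mu+1}P$ and $\Phi_3T^{\nu+1}Q$ are strategies, so \eqref{eq:normal} proves the norm bound.

For $(d,D)$ equal to $(0,M^8)$, $(M^8,M^{16})$, or $(2M^{16},M^{24})$, the factor in Lemma~\ref{lem:tail} is at most $\tau=e^{-M/4}$. Recall that admissible maps commute with $T$ and with truncation, and that $\Norm V,\Norm W\le2^r$. Truncating Bob's amplitude changes the test vector by at most $16^r\tau$. The vector $(\Phi_3\widetilde W)\Omega_j$ has degree at most $M^8$ and norm at most $2\cdot8^r$, so truncating Alice's amplitude next costs at most $2\cdot16^r\tau$. The vector on which $\Phi_1TX$ now acts has degree at most $2M^{16}$ and norm at most two. The last truncation therefore costs at most $2\tau$. The total is at most $5\cdot16^r\tau\le1/M$, because $r\le M/K$.
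\end{proof}

\section{A common random projection for operator polynomials}\label{sec:proj}
Choose labels $\sigma(1),\dots,\sigma(n)$ independently and uniformly from $[N]$. For $x\in\cM_A$ or $x\in\cM_B$, let $x^{(a)}$ denote $x$ acting on copy $a$ among $N$ copies. Define
\[
\theta_i(x)=x^{(\sigma(i))}-\frac1N\sum_{a=1}^Nx^{(a)}+\psi(x)1.
\]
Thus $\theta_i(1)=1$ and $\E\theta_i(x)=\psi(x)1$. Let $\Theta(x_1\otimes\dots\otimes x_n)$ be the product of $\theta_1(x_1),\dots,\theta_n(x_n)$, averaged over all $n!$ orders of the factors, and extend linearly. Both parties use the same labels. The map $\Theta$ is unital and commutes with adjoints, but it is neither positive nor multiplicative. We show that it nearly preserves bounded expressions of low degree.

Fix $k\ge2$ and algebras $\cM_1,\dots,\cM_k\in\{\cM_A,\cM_B\}$. On $\cV=\cM_1\otimes\dots\otimes\cM_k$, consider the functional
\[
\lambda(x_1\otimes\dots\otimes x_k)=\psi(x_1x_2\cdots x_k).
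\]
For $S\subseteq[k]$, let $\cV_S$ be spanned by the tensors that are centered in the positions of $S$ and equal to $1$ elsewhere. Then $\cV=\bigoplus_S\cV_S$. Let $\cZ$ be the space of functionals that vanish on every $\cV_S$ with $|S|\le1$.

\begin{lemma}\label{lem:span}
The space $\cZ$ is spanned by the functionals $\lambda\circ(\phi_1\otimes\dots\otimes\phi_k)-\lambda$, where each $\phi_q$ is a unital completely positive map of $\cM_q$ preserving the marginal of $\psi$.
\end{lemma}
\begin{proof}
These functionals lie in $\cZ$. For the converse, we first check that $\lambda$ is nonzero on $\cV_S$ when $|S|\ge2$. Both local dimensions are at least two, since $\psi$ is not a product state. In an eigenbasis of a marginal, the off-diagonal matrix units $E_{ab}$ are centered. Moreover, $E_{aa}=E_{ab}E_{ba}$, and $E_{ab}=yE_{ab}$ for a suitable centered diagonal $y$. Hence products of two centered elements span the whole algebra. By induction, so do products of any larger fixed number. If all positions of $S$ belong to one party, the claim now follows from $\psi(1)=1$. Otherwise it follows because $\psi(x\otimes y)\ne0$ for some centered $x,y$.

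Let $\ell_q$ be an adjoint-preserving linear map of $\cM_q$ with $\ell_q(1)=0$ and centered range. The map $T_0$ has a positive definite Choi matrix, because the marginal is invertible. Thus $\phi_q=T_0+t_q\ell_q$ is allowed for all small real $t_q$. Extracting the coefficient of $\prod_{q\in S}t_q$ shows that the span contains
\[
\lambda\circ\Bigl(\bigotimes_{q\in S}\ell_q\otimes\bigotimes_{q\notin S}T_0\Bigr).
\]
By complex linearity, the requirement that $\ell_q$ preserve adjoints can be dropped. Choose an elementary tensor $\bigotimes_qy_q\in\cV_S$ on which $\lambda$ is nonzero, and let each $\ell_q$ range over the maps into $\CC y_q$ that kill $1$. We obtain every product functional supported on $\cV_S$. These span $\cZ$ as $S$ varies.
\end{proof}

\begin{lemma}\label{lem:projection}
Let $Y_q=(Y_{q,a})_a$ be finite arrays of elements of $\cM_q^{\otimes n}$ of degree at most $D$, where $D\ge1$. For fixed scalars $c_{a_1\dots a_k}$, put
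\[
F(Y_1,\dots,Y_k)=\sum_{a_1,\dots,a_k}c_{a_1\dots a_k}\,\psi(Y_{1,a_1}\cdots Y_{k,a_k}).
\]
Suppose $|F(\Phi_1Y_1,\dots,\Phi_kY_k)|\le1$ for all admissible $\Phi_1,\dots,\Phi_k$. There is $C=C(\psi,k)$ such that, for $N\ge CD^4$,
\[
\bigl|\E_\sigma F(\Theta Y_1,\dots,\Theta Y_k)-F(Y_1,\dots,Y_k)\bigr|\le\frac{CD^4}N.
\]
The constant $C$ is locally bounded on the set of non-product states with given marginals.
\end{lemma}
\begin{proof}
Regroup $\sum c_{a_1\dots a_k}Y_{1,a_1}\otimes\dots\otimes Y_{k,a_k}$ by sites to obtain a tensor $\mathbf Y\in\cV^{\otimes n}$ with $F(Y_1,\dots,Y_k)=\lambda^{\otimes n}(\mathbf Y)$. Constants $C_1,C_2,\dots$ below depend only on $\psi$ and $k$.

\emph{Derivative bounds.} Choose a basis $e_1,\dots,e_J$ of $\cZ$ among the functionals of Lemma~\ref{lem:span}, and put
\[
G(t_1,\dots,t_J)=\Bigl(\lambda+\sum_\kappa t_\kappa e_\kappa\Bigr)^{\otimes n}(\mathbf Y).
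\]
The tensor $\mathbf Y$ is a sum of terms that equal $1\otimes\dots\otimes1$ at all but $kD$ sites, and every $e_\kappa$ vanishes on that element. Thus $G$ has degree at most $kD$. For $t\in[0,1/J]^J$, the functional $\lambda+\sum t_\kappa e_\kappa$ is a convex combination of $\lambda$ and the functionals $\lambda+e_\kappa$. Consequently $G(t)$ is an average of values $F(\Phi_1Y_1,\dots,\Phi_kY_k)$ with admissible maps, and $|G|\le1$ on this cube. Repeated use of Markov's inequality gives
\begin{equation}\label{eq:markov}
|\partial_{\kappa_1}\cdots\partial_{\kappa_p}G(0)|\le(2Jk^2D^2)^p.
\end{equation}

\emph{Expansion by interacting sites.} For $I\subseteq[n]$, define a functional on $\cV^{\otimes I}$ by
\[
\Lambda_I\Bigl(\bigotimes_{i\in I}(x_{i1}\otimes\dots\otimes x_{ik})\Bigr)=\E_\sigma\,\psi\Bigl(\Theta\bigl(\textstyle\bigotimes_{i\in I}x_{i1}\bigr)\cdots\Theta\bigl(\textstyle\bigotimes_{i\in I}x_{ik}\bigr)\Bigr),
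\]
where identities are placed at the sites outside $I$. Put $\Gamma_I=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}\Lambda_{I'}\otimes\lambda^{\otimes(I\setminus I')}$. M\"obius inversion gives
\begin{equation}\label{eq:expansion}
\E_\sigma F(\Theta Y_1,\dots,\Theta Y_k)=\Lambda_{[n]}(\mathbf Y)=\sum_{I\subseteq[n]}\bigl(\Gamma_I\otimes\lambda^{\otimes([n]\setminus I)}\bigr)(\mathbf Y).
\end{equation}
The empty set contributes $F(Y_1,\dots,Y_k)$. Because the products are symmetrized, $\Gamma_I$ is a symmetric tensor that depends only on $p=|I|$.

We claim that $\Gamma_I\in\cZ^{\otimes I}$. If the argument at site $i$ is $1\otimes\dots\otimes1$, the terms indexed by $I'$ and $I'\cup\{i\}$ cancel. Suppose instead that it has one centered factor $x$ and identities elsewhere. Terms with $i\notin I'$ vanish because $\psi(x)=0$. Terms with $i\in I'$ are linear in $\theta_i(x)$, which has mean zero and is independent of the other labels. They vanish too, and the claim follows.

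\emph{Size of $\Gamma_I$.} Give each site $k$ further independent uniform labels $\sigma(i,1),\dots,\sigma(i,k)$. By multilinearity, $\Lambda_{I'}$ is unchanged if we replace each $\theta_i(x_{iq})$ by
\begin{equation}\label{eq:labels}
x_{iq}^{(\sigma(i))}-x_{iq}^{(\sigma(i,q))}+\psi(x_{iq})1
\end{equation}
and also average over the new labels. Condition on all $(k+1)p$ labels of the sites in $I$. Call a site \emph{isolated} if each of its labels occurs exactly once in this list. If $i$ is isolated, its operators act on copies that no other site uses, so their expectation factors out. The copy $\sigma(i,q)$ occurs in only one factor, and taking the expectation over that copy cancels the last two terms of \eqref{eq:labels}. Thus site $i$ contributes exactly $\lambda$, and the alternating sum defining $\Gamma_I$ is zero.

If no site is isolated, at least $p$ labels take part in coincidences, so at least $\lceil p/2\rceil$ labels repeat an earlier label in the list. This has probability at most $2^{(k+1)p}((k+1)p/N)^{\lceil p/2\rceil}$. When all $\Norm{x_{iq}}\le1$, the alternating sum never exceeds $2^p3^{kp}$ in modulus. Write
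\[
\Gamma_I=\sum\gamma_{\kappa_1\dots\kappa_p}\,e_{\kappa_1}\otimes\dots\otimes e_{\kappa_p}.
\]
Fix vectors in $\cV$ dual to the $e_\kappa$, each written as a finite sum of elementary tensors. Evaluating $\Gamma_I$ on their tensor products gives
\begin{equation}\label{eq:gamma}
|\gamma_{\kappa_1\dots\kappa_p}|\le C_1^p\,(p/N)^{\lceil p/2\rceil}.
\end{equation}

\emph{Summation.} By symmetry, the sets of size $p$ contribute
\[
\frac1{p!}\sum_{\kappa_1,\dots,\kappa_p}\gamma_{\kappa_1\dots\kappa_p}\,\partial_{\kappa_1}\cdots\partial_{\kappa_p}G(0)
\]
to \eqref{eq:expansion}. By \eqref{eq:markov}, \eqref{eq:gamma}, and $p^p\le e^pp!$, this has modulus at most $(C_2D^2)^pN^{-\lceil p/2\rceil}$. For $N\ge2C_2^2D^4$, the sum over $p\ge1$ is at most $C_3D^4/N$.

The space $\cZ$ and the allowed maps $\phi_q$ depend only on the marginals. Maps that give a basis for one state also give a basis for nearby states with the same marginals, and the dual vectors can be chosen continuously. This proves the last assertion.
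\end{proof}

\section{Isometric rounding and proof of the main theorem}\label{sec:proof}
A projected isometry may have large operator norm. The next lemma shows that its polar factor still acts correctly on the vectors that matter. It lets us compare the two runs one step at a time, so Lemma~\ref{lem:projection} is needed only for $k=6$, whatever the number of rounds.

\begin{lemma}\label{lem:polar}
Let $Y=U(Y^*Y)^{1/2}$, where $U$ is an isometry. For all vectors $v,v'$,
\[
\Norm{Uv-v'}\le\Norm{Yv-v'}+\Norm{Y^*v'-v}.
\]
\end{lemma}
\begin{proof}
The operator $UY^*=U(Y^*Y)^{1/2}U^*$ is positive, and $UY^*U=Y$. Hence
\[
(1+UY^*)(Uv-v')=(Yv-v')-U(Y^*v'-v).
\]
The inverse of $1+UY^*$ is a contraction.
\end{proof}

\subsection{Proof of the simulation theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use the parameters in \eqref{eq:param}, and let the seed be $\omega=(\mu,\nu,\sigma)$. Alice first replaces each of her Gram operators $P_t$ by $(1-1/M)P_t+2^{-t}1/M$, and we call the resulting strategy $P$. Let $U_t$ be the canonical isometries \eqref{eq:canonical} of $T^\mu P$. The isometries of $\mathsf A_\omega$ are polar factors of
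\[
\Theta\bigl((TU_t)^{\le M^{24}}\bigr):\ \CC^2\otimes\CC^{4^{t-1}}\otimes A^{\otimes N}\to\CC^2\otimes\CC^{4^t}\otimes A^{\otimes N}.
\]
They can be chosen to be isometries because the target space is the larger one. Bob does the same with $Q$ and $\nu$. Each new device depends only on the seed and on the corresponding old device, and it has the stated memory.

Fix a referee. The first replacement changes the acceptance probability by at most $2/M$. Apply Lemma~\ref{lem:noise} with $d=M$. We have $1-(1-s)^{\mu+\nu+2}\le2Ls=2M^{-3}$ and $2^{8r+1}\rho^M\le2^{8r+1}e^{-Kr/\varepsilon}\le\varepsilon/2$. Together with Lemma~\ref{lem:smooth}, this gives
\begin{equation}\label{eq:acc1}
\bigl|\E\Norm{\Pi\xi_m}^2-\acc(\mathsf A,\mathsf B)\bigr|\le\varepsilon/2+O(1/M).
\end{equation}

Let $\widehat\Omega_j$ be the vector in \eqref{eq:state} with $N$ copies in place of $n$, and define
\[
\widehat\xi_j=(\Theta\widetilde V_t\otimes\Theta\widetilde W_{t'})\widehat\Omega_j,\qquad\widehat X_j=\Theta\widetilde X_j.
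\]
Fix $\mu,\nu$ for the moment. The inner product of two test vectors $\mathsf v(\widetilde X,\widetilde V,\widetilde W)$ is an expression $F$ as in Lemma~\ref{lem:projection}, with $k=6$ and $D=M^{24}$. Its six arrays are the entries of the three matrices in the second vector and the adjoints of the entries of those in the first. Its scalar coefficients are determined by the referee. By Lemma~\ref{lem:test}, it remains bounded by $4$ when arbitrary admissible maps are applied to the six arrays. With $C_\psi$ large enough in \eqref{eq:N}, applying $\Theta$ therefore changes it by $O(M^{-2})$ in expectation over $\sigma$.

The squares of the two quantities in \eqref{eq:defects}, and also $\Norm{\Pi\xi_m}^2$, are sums of at most four inner products of test vectors. Lemma~\ref{lem:test} with identity maps shows that truncation moves each of these vectors by at most $1/M$. Averaging over the whole seed, we conclude that
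\begin{equation}\label{eq:newdefects}
\E\Norm{\widehat X_jR_j\widehat\xi_{j-1}-\widehat\xi_j}^2=O(M^{-2}),\qquad\E\Norm{\widehat X_j^*\widehat\xi_j-R_j\widehat\xi_{j-1}}^2=O(M^{-2}),
\end{equation}
and
\begin{equation}\label{eq:acc2}
\E\Norm{\Pi\widehat\xi_m}^2=\E\Norm{\Pi\xi_m}^2+O(1/M).
\end{equation}

Let $v_j$ be the actual state after $j$ steps with the new devices. Then $v_0=\widehat\xi_0$, and $v_j$ is obtained by applying the polar factor of $\widehat X_j$ to $R_jv_{j-1}$. By Lemma~\ref{lem:polar},
\[
\Norm{v_j-\widehat\xi_j}\le\Norm{v_{j-1}-\widehat\xi_{j-1}}+\Norm{\widehat X_jR_j\widehat\xi_{j-1}-\widehat\xi_j}+\Norm{\widehat X_j^*\widehat\xi_j-R_j\widehat\xi_{j-1}}.
\]
Minkowski's inequality and \eqref{eq:newdefects} give $(\E\|v_m-\widehat\xi_m\|^2)^{1/2}=O(r/M)$. Since $v_m$ is a unit vector, $\E\Norm{\Pi v_m}^2$ and $\E\|\Pi\widehat\xi_m\|^2$ differ by $O(r/M)$. By \eqref{eq:acc1} and \eqref{eq:acc2}, the total error is $\varepsilon/2+O(r/M)$. This is at most $\varepsilon$ when $K$ is large.

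Apart from $\rho$, the state enters only through the constant in Lemma~\ref{lem:projection}. That lemma does not require $\rho<1$. The states $\psi_\eta$ with $0\le\eta\le1/2$ form a compact set of non-product states with the same marginals, so one constant serves all of them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:newman}]
Each input selects a device with at most $c+1$ calls. The referee acts as the channel. It fetches each message qubit from the sender, dephases it if the message is classical, delivers it to the receiver, and finally reads the output bit. The new devices, connected in the same way, form a protocol with the same schedule. Apply Theorem~\ref{thm:main} with error $\varepsilon/2$. As in Newman's argument \cite{New91}, Hoeffding's inequality and a union bound over the $2^{2\ell}$ inputs give a list of $O(\ell/\varepsilon^2)$ seeds whose average adds at most $\varepsilon/2$ to every error probability.

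For the last assertion, take $\delta=1/3$ and $\varepsilon=1/12$. Alice prepares the copies, picks a seed from the list, and sends Bob his shares and the index of the seed. A constant number of repetitions restores error $1/3$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:games} and~\ref{cor:nexp}]
In a game, each question selects a device that returns its answer in $r=\lceil\log_2S\rceil$ calls. Invalid answer strings are read as a fixed answer. Apply Theorem~\ref{thm:main} to each pair of questions, average over the questions, and fix the best seed.

In a proof system, the verifier is a referee with polynomially many calls. Take $\varepsilon$ to be a quarter of the gap and again fix the best seed. The provers then need only polynomially many copies and polynomially many qubits of memory. As in \cite{KM03}, a nondeterministic exponential-time machine guesses their isometries to exponential precision and computes the acceptance probability.
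\end{proof}

\subsection{Depolarized EPR pairs and the limits of the bound}\label{sec:example}
Take $\eta\le1/20$, and let each device hand over its halves of $r$ copies of $\psi_\eta$. A Bell measurement on one copy has entropy below $1/2$ bit. For large $r$, the $r$ outcomes therefore lie in a fixed set of at most $2^{r/2}$ strings with probability at least $3/4$. Let the referee test for this event. A state produced from $N$ copies by local operations and shared randomness is a mixture of pure states of Schmidt rank at most $2^N$. It gives each string of Bell outcomes probability at most $2^{N-r}$. Simulation with error $1/4$ thus requires $N\ge r/2-1$.

At $\eta=0$ no bound exists at all. The halting problem reduces to approximating, within a fixed constant, the value of games with constant-length answers and unlimited perfect EPR pairs \cite{JNV20,DFN24}. A finite $N$ depending only on $r$ and $\varepsilon$ would make this approximation computable.

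\end{document}
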